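# Real periodic elliptic operators on planar domains have no flat bands

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that real, self-adjoint, periodic, second-order elliptic operators on connected periodic planar domains have purely absolutely continuous spectrum. The coefficients need only be bounded and measurable. The domain may be singly or doubly periodic and may have any number of holes. For the Dirichlet problem no boundary regularity is needed. This covers waveguides with obstacles, perforated planes, and two-dimensional photonic crystals with discontinuous coefficients. The reality assumption cannot be dropped: we construct a planar operator with Hermitian coefficients and a compactly supported eigenfunction.

## 1. Introduction

Qiu, Lin, Xie and Zhang [20] construct interface modes in a waveguide containing a periodic array of obstacles. They assume that the Dirac energy is not an eigenvalue of the periodic structure (Assumption 1.1(3)). They remark that the point spectrum of such a structure is believed to be empty, but that a proof is an open question (Remark 1.3). This is an instance of the absolute continuity problem for periodic operators, surveyed in [12]. We solve that problem in the plane for real coefficients.

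### Results

Let $\Gamma$ be a discrete group of translations of $\mathbb R^2$ of rank $r\in\{1,2\}$. Let $\Omega$ be a nonempty, connected, open, $\Gamma$-invariant set. If $r=1$, assume that $\Omega$ lies in a strip parallel to $\Gamma$.

Let $\Sigma\subset\partial\Omega$ be closed and $\Gamma$-invariant; it will carry the Dirichlet condition. Let $H^1_\Sigma(\Omega)$ be the closure in $H^1(\Omega)$ of the restrictions of functions in $C_c^\infty(\mathbb R^2\setminus\Sigma)$. Put $X=\Omega/\Gamma$, and let $\mathcal V$ be the closure in $H^1(X)$ of the restrictions of smooth periodic functions on $\mathbb R^2$ that vanish near $\Sigma$. We assume:

**(C)** The embedding $\mathcal V\subset L^2(X)$ is compact.

This holds for every $\Omega$ if $\Sigma=\partial\Omega$, and for every $\Sigma$ if $\Omega$ is Lipschitz.

Let a symmetric matrix field $A$, a vector field $b$ and functions $V,\rho$ be **real, bounded, measurable and periodic**, with $A$ and $\rho$ uniformly positive. Let $H$ be the self-adjoint operator in $L^2(\Omega,\rho\,dx)$ with quadratic form
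$$
\int_\Omega A\nabla u\cdot\nabla\bar u+b\cdot\nabla|u|^2+V|u|^2,\qquad u\in H^1_\Sigma(\Omega).
$$

**Theorem 1.** *The spectrum of $H$ is purely absolutely continuous.*

The term with $b$ includes Robin conditions. Indeed, if $\Omega$ is Lipschitz and $\beta$ is real, bounded and periodic, then $F\mapsto\int_{\partial X}\beta F$ is bounded on $W^{1,1}(X)$. By Hahn–Banach it equals $\int_X b\cdot\nabla F+V'F$ for some bounded real $b,V'$.

Theorem 1 therefore applies to:

* the Dirichlet Laplacian on every domain $\Omega$ as above;
* the Neumann, Robin and mixed problems on every Lipschitz waveguide or perforated plane. In particular, Assumption 1.1(3) of [20] always holds, whatever the size or symmetry of the obstacles;
* both polarizations of in-plane waves in a two-dimensional photonic crystal whose permittivity and permeability are real, bounded and uniformly positive, with or without perfectly conducting Lipschitz inclusions.

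For bounded measurable coefficients, Theorem 1 is false in dimension three, by Filonov's example [7]. Our second result shows that it is also false in the plane for complex Hermitian coefficients, which describe gyrotropic media.

**Theorem 2.** *For every $\epsilon>0$ there is a bounded, measurable, uniformly positive Hermitian matrix field $A$ on $\mathbb R^2$, equal to $I$ outside a disc and with $\|\operatorname{Im}A\|_\infty\le\epsilon$, such that $-\operatorname{div}(A\nabla u)=u$ has a nonzero Lipschitz solution supported in that disc. Repeating the disc periodically gives a periodic operator with an eigenvalue of infinite multiplicity.*

### Previously known results

Thomas [23] proved absolute continuity for $-\Delta+V$ by complexifying the quasimomentum. For variable coefficients or domains with boundary, the best earlier results known to me are these.

* **The whole plane.** Morame [19] treated smooth metrics. Birman, Suslina, Shterenberg, Shargorodsky, Sobolev and Danilov lowered the regularity; see [5, 6, 21] and their references. The conformal class of $A$ may be measurable, but $\det A$ must have Sobolev regularity. This excludes a crystal made of two isotropic materials.
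* **Waveguides.** Simply connected, piecewise smooth planar waveguides were treated in [21, 22].
* **Mirror symmetry.** Friedlander [9] treated mirror-symmetric operators and waveguides.
* **Measurable coefficients on $\mathbb R^d$.** Armstrong, Kuusi and Smart [2] excluded eigenvalues near the bottom of the spectrum. Fu and Huang [10] recently excluded them for generic $A$.
* **Perforated space.** The preprint [14] states absolute continuity for $-\Delta+V$ on $\mathbb R^d$ with smooth periodic Dirichlet holes. Its proof uses an orthogonality identity valid on $H^2_0$. On the operator domain $H^2\cap H^1_0$ that identity acquires a multiple of the boundary term $\int\nu_1|\partial_\nu u|^2$, which has no sign, so the argument appears incomplete. We do not use it.

Several of these results allow magnetic potentials, which Theorem 1 does not. We do not address the conjecture for smooth coefficients in dimensions $d\ge3$.

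### Method

A flat band produces a continuous family of *real* solutions $u_t$ with $u_t(x+e_1)=e^tu_t(x)$. Each one determines its own conformal structure, in which the principal part of its equation is the Laplacian. Thomas's estimate applies in that structure if $tL\in\pi+2\pi\mathbb Z$, where $L$ is a conformal modulus. We cannot choose such a $t$ in advance, because $L$ depends on $u_t$. However, $tL$ tends to infinity and, after a regularization, is continuous in $t$. So it must take such a value.

To handle the boundary, we fill the holes with an auxiliary medium and prove estimates that do not depend on the filling.

Solution-dependent Beltrami coefficients go back to Bers and Nirenberg [4]. Combining them with division by a positive solution is a device from unique continuation [1, 16]. Periodic isothermal coordinates were used in [13, 21]. The new steps are the intermediate value argument along real Floquet solutions and the estimates uniform in the filling.

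## 2. A path of real Floquet solutions

After an affine change of variables, either $\Gamma=\mathbb Z^2$, or $\Gamma=\mathbb Ze_1$ and $\overline\Omega\subset\mathbb R\times(0,\frac12)$.

The Floquet transform represents $H$ as a direct integral of operators $H(k)$, $k\in\mathbb R^r$, with form domain $\mathcal V$. They form an analytic family and, by (C), have compact resolvents. Such a direct integral has no singular continuous spectrum, and each of its eigenvalues is an eigenvalue of every $H(k)$; see [8] and [12, §6].

It thus suffices to exclude eigenvalues. **In §§2–6 we assume that $\lambda$ is an eigenvalue of $H$ and derive a contradiction.** Replacing $V$ by $V-\lambda\rho$, we take $\lambda=0$. Define the bilinear forms
$$
a^t(f,g)=\int_X A(\nabla f+tfe_1)\cdot(\nabla g-tge_1)+b\cdot\nabla(fg)+Vfg. \tag{1}
$$

**Lemma 3.** *There is a continuous path of real functions $f_t\in\mathcal V$, $t\in\mathbb R$, with $\|f_t\|_{H^1(X)}=1$ and $a^t(f_t,g)=0$ for all $g\in\mathcal V$.*

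*Proof.* The operator $T(t):\mathcal V\to\mathcal V^*$ defined by $a^t$ is polynomial in $t\in\mathbb C$. By (C) it is a compact perturbation of a coercive operator, so it is Fredholm of index zero. For $t=ik_1$ with $k_1$ real, $a^t(f,\bar g)$ is the form of $H(k_1e_1)$, so $T(t)$ has a kernel. By the analytic Fredholm theorem it has a kernel for every $t\in\mathbb C$.

Now restrict to real $t$ and real functions. Near any $t_*$, Lyapunov–Schmidt reduction identifies $\ker T(t)$ analytically with the kernel of a real analytic square matrix. Put this matrix in Smith normal form over the ring of convergent power series. Its diagonal entries are powers of $t-t_*$ or zero, and at least one is zero.

Hence the kernels form a vector bundle of positive rank off a discrete set, and this bundle extends uniquely across that set inside $\ker T(t)$. A vector bundle over $\mathbb R$ is trivial, so it has a continuous unit section. ∎

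**Conventions.** Put $\mathbb T=\mathbb R^2/\mathbb Z^2$, identify $\mathbb R^2$ with $\mathbb C$, and write $\|\cdot\|_Q$ for the norm of $L^2(Q)$.

If $r=1$, we add to $X\subset\mathbb T$ its mirror image under $x\mapsto\bar x$. We reflect $\Sigma$, the coefficients and $f_t$ accordingly, and keep the notation $X,\Sigma,\mathcal V$. The two copies have disjoint closures, so (C) and Lemma 3 remain valid. Every construction in §3 respects this symmetry. The symbol $\Omega$ still denotes the original connected domain.

A *$t$-function* is a function $w$ such that $e^{-tx_1}w$ is $\mathbb Z^2$-periodic. For $t$-functions, the equation $-\operatorname{div}(\sigma\nabla w)=F$ means that
$$
\int_{\mathbb T}\sigma\nabla w\cdot\nabla\psi=\int_{\mathbb T}F\psi
$$
for all continuous $(-t)$-functions $\psi\in H^1_{\rm loc}$.

## 3. Filling the holes

We replace the boundary value problem by an equation on the whole torus whose lower-order terms are supported inside $X$.

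**Proposition 4.** *There are compact sets $K_0\subset K_1\subset\dots\subset X$, a constant $C_0$ and a continuous function $\kappa:X\to[1,\infty)$ with the following property. For every sequence $\delta_n>0$ there are real $\sigma_t,w_t,q_t,E_t$, defined for $t\ge1$ and mirror-symmetric if $r=1$, such that:*

*(a) $\sigma_t$ is a bounded, uniformly positive, symmetric matrix field on $\mathbb T$, with $\kappa^{-1}\le\sigma_t\le\kappa$ on $X$, and $w_t$ is a continuous $t$-function. The maps $t\mapsto\sigma_t\in L^\infty(\mathbb T)$ and $t\mapsto e^{-tx_1}w_t\in H^1(\mathbb T)$ are continuous.*

*(b) $-\operatorname{div}(\sigma_t\nabla w_t)=q_tw_t+E_t$, where $q_t$ is periodic and $|q_t|\le C_01_{K_0}$.*

*(c) For $n\le t<n+1$, the periodic function $e^{-tx_1}E_t$ vanishes outside $K_{n+1}$, and*
$$
\|e^{-tx_1}E_t\|_{K_{n+1}}<\delta_n\|e^{-tx_1}w_t\|_{K_{n+1}}.
$$

*Proof.* **Step 1: approximating forms.** Put $X^c=\mathbb T\setminus X$ and extend $b,V$ by zero. For $0<\varepsilon\le1$ let
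$$
A_\varepsilon=A1_X+\varepsilon^2I\,1_{X^c},\qquad
P_\varepsilon=\varepsilon^{-4}\big(2\varepsilon-\operatorname{dist}(x,\Sigma)\big)_+,\qquad
V_\varepsilon=V+\varepsilon1_{X^c}+P_\varepsilon,
$$
where $\operatorname{dist}(x,\emptyset)=\infty$. Define $a^t_\varepsilon$ on $H^1(\mathbb T)$ by (1), with $\mathbb T,A_\varepsilon,V_\varepsilon$ in place of $X,A,V$. Set
$$
N_\varepsilon(f)^2=\|f\|_{H^1(X)}^2+\int_{X^c}(\varepsilon^2|\nabla f|^2+\varepsilon f^2)+\int_{\mathbb T}P_\varepsilon f^2 .
$$

*Claim.* If $\varepsilon^{(j)}\to0$ and $N_{\varepsilon^{(j)}}(g_j)$ is bounded, then a subsequence of $g_j|_X$ converges, weakly in $H^1(X)$ and strongly in $L^2(X)$, to an element of $\mathcal V$.

To see this, write $\varepsilon=\varepsilon^{(j)}$ and let $\chi_j=\min\{1,(2\operatorname{dist}(x,\Sigma)/\varepsilon-1)_+\}$. Since $P_\varepsilon\ge\varepsilon^{-3}$ wherever $\chi_j\ne1$,
$$
\|(1-\chi_j)g_j\|_{\mathbb T}^2=O(\varepsilon^3),\qquad \|g_j\nabla\chi_j\|_{\mathbb T}^2=O(\varepsilon).
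$$
The functions $\chi_jg_j$ vanish near $\Sigma$, so by mollification their restrictions lie in $\mathcal V$. They are bounded there, and (C) proves the claim.

**Step 2: coercivity.** There is $c_0>0$ such that, for each integer $n\ge0$ and some $m_n>0$,
$$
a^t_\varepsilon(f,f)=a^0_\varepsilon(f,f)-t^2\!\int_{\mathbb T}(A_\varepsilon)_{11}f^2\ \ge\ 2c_0N_\varepsilon(f)^2-m_n\|f\|_X^2
$$
whenever $0\le t\le n+1$ and $\varepsilon(n+1)^2\le\frac12$.

Let $X_j=\{x:\operatorname{dist}(x,X^c)\ge1/j\}$. For large $j$ and all $\varepsilon\le1/j$ we have $m_n\|f\|^2_{X\setminus X_j}\le c_0N_\varepsilon(f)^2$. Otherwise, counterexamples normalized by $N_\varepsilon=1$ would have no convergent subsequence in $L^2(X)$, contrary to the claim.

We obtain increasing compact sets $K_n\subset X$ and decreasing numbers $\varepsilon_n>0$ such that, with $W_n=m_n1_{K_n}$,
$$
a^t_\varepsilon(f,f)+\int W_nf^2\ge c_0N_\varepsilon(f)^2\qquad(0\le t\le n+1,\ 0<\varepsilon\le\varepsilon_n). \tag{2}
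$$
We may assume that $K_0$ meets each component of $X$ in positive measure. Letting $\varepsilon\to0$ for smooth $f$ vanishing near $\Sigma$, and using density, gives
$$
a^t(f,f)+\int W_nf^2\ge c_0\|f\|_{H^1(X)}^2\qquad(0\le t\le n+1,\ f\in\mathcal V). \tag{3}
$$

**Step 3: resolvents.** For $F\in L^2(X)$, Lax–Milgram gives a unique $f=R^{n,t}_\varepsilon F\in H^1(\mathbb T)$ with
$$
a^t_\varepsilon(f,g)+\int W_nfg=\int_XFg\qquad(g\in H^1(\mathbb T)).
$$
It depends continuously on $(\varepsilon,t,F)$ for $\varepsilon>0$. Define $R^{n,t}_0F\in\mathcal V$ in the same way, using $a^t$ and (3). Then
$$
R^{n,t'}_\varepsilon F'\to R^{n,t}_0F\ \text{ in }L^2(X)\qquad\text{as }(\varepsilon,t',F')\to(0,t,F). \tag{4}
$$
Indeed, (2) bounds $N_\varepsilon$ of the left side, so the claim provides subsequential limits in $\mathcal V$. Test with a smooth $g$ vanishing near $\Sigma$. Then $P_\varepsilon g=0$ for small $\varepsilon$, and the integral over $X^c$ is $O(\varepsilon^{1/2})$. So every limit equals $R^{n,t}_0F$.

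We also use the De Giorgi–Nash estimate [11, Theorem 8.24]. It bounds a local Hölder norm of a solution by the $L^2$ norms of the solution and of the right side. Here it is uniform on $\mathbb T$ when $\varepsilon$ stays away from zero. It is uniform in $\varepsilon$ on compact subsets of $X$, because $P_\varepsilon\le16\operatorname{dist}(x,\Sigma)^{-3}$. In particular, $R^{n,t}_\varepsilon F$ also depends continuously on $(\varepsilon,t,F)$ in $C(\mathbb T)$ for $\varepsilon>0$.

**Step 4: a positive function.** Let $\varphi_\varepsilon=R^{0,0}_\varepsilon1_{K_0}$ for $0\le\varepsilon\le\varepsilon_0$. Testing with the negative part and using (2) shows that $\varphi_\varepsilon\ge0$ for $\varepsilon>0$. By (4), also $\varphi_0\ge0$.

By the weak Harnack inequality [11, Theorem 8.18], a nonnegative supersolution on a connected set is positive or identically zero. Thus $\varphi_\varepsilon>0$ on $\mathbb T$ for $\varepsilon>0$, and $\varphi_0>0$ on $X$. By Step 3, $\varphi_\varepsilon(x)$ is jointly continuous on $[0,\varepsilon_0]\times X$. Hence there are a continuous $\kappa$ and a constant $C_0$, both independent of $\varepsilon$, with
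$$
\kappa^{-1}\le\varphi_\varepsilon^2A\le\kappa\ \text{ on }X,\qquad
|\varphi_\varepsilon(W_0\varphi_\varepsilon-1_{K_0})|\le C_01_{K_0}.
$$

**Step 5: the construction.** Let $\varepsilon(t)>0$ be continuous on $[1,\infty)$, with $\varepsilon(t)\le\varepsilon_{n+1}$ on $[n,n+1]$. For $n\ge1$ put $\theta_n(t)=(1-|t-n|)_+$, and for $|t-n|\le1$ put $h_{n,t}=R^{n,t}_{\varepsilon(t)}(W_nf_t)$. Set
$$
h_t=\sum_n\theta_n(t)h_{n,t},\qquad F_t=\sum_n\theta_n(t)W_n(f_t-h_{n,t}).
$$
Then $a^t_{\varepsilon(t)}(h_t,g)=\int F_tg$ for all $g$. Writing $\varepsilon=\varepsilon(t)$ and $\varphi=\varphi_{\varepsilon(t)}$, define
$$
\sigma_t=\varphi^2A_\varepsilon,\qquad w_t=e^{tx_1}h_t/\varphi,\qquad q_t=\varphi(W_0\varphi-1_{K_0}),\qquad E_t=e^{tx_1}\varphi F_t .
$$
Property (a) follows from Steps 3 and 4, since $H^1(\mathbb T)\cap C(\mathbb T)$ is a Banach algebra. For a test function $\psi$, expanding and using the symmetry of $A_\varepsilon$ gives
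$$
\int_{\mathbb T}\sigma_t\nabla w_t\cdot\nabla\psi
=a^t_\varepsilon(h_t,e^{tx_1}\varphi\psi)-a^0_\varepsilon(\varphi,\varphi w_t\psi)
=\int_{\mathbb T}(E_t+q_tw_t)\psi .
$$
This is (b).

For (c), let $t\in[n,n+1]$. Then $F_t$ vanishes outside $K_{n+1}$. We have $R^{j,t}_0(W_jf_t)=f_t$ for $j=n,n+1$. So by (4), $h_t-f_t$ and $F_t$ tend to zero in $L^2(X)$, uniformly in $t$, as $\sup_{[n,n+1]}\varepsilon\to0$.

On the other hand, (3) gives $m_{n+1}\|f_t\|^2_{K_{n+1}}\ge c_0$, and $\varphi_\varepsilon^{\pm1}$ are bounded on $K_{n+1}$ uniformly in $\varepsilon$. Hence (c) holds once $\varepsilon(t)$ lies below a positive threshold on each interval $[n,n+1]$. A single continuous positive function satisfies all these requirements. ∎

## 4. Periodic quasiconformal maps

An *$M$-quasiconformal map* is an orientation-preserving embedding $\Phi\in H^1_{\rm loc}$ of a planar domain into $\mathbb C$ with $|D\Phi|^2\le MJ_\Phi$ almost everywhere. Here $|D\Phi|$ is the operator norm and $J_\Phi$ is the Jacobian. Equivalently, $\bar\partial\Phi=\mu\,\partial\Phi$ with $|\mu|\le\frac{M-1}{M+1}$. We use three standard facts [3, 15].

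* **(Q1)** If $\|\mu\|_\infty<1$, the equation $\bar\partial\Phi=\mu\,\partial\Phi$ has a quasiconformal solution mapping $\mathbb C$ onto $\mathbb C$. It is unique up to composition with a complex affine map.
* **(Q2)** $J_\Phi>0$ almost everywhere. Both $\Phi$ and $\Phi^{-1}$ preserve null sets and continuous $H^1_{\rm loc}$ functions. The chain rule and the change of variables formula hold.
* **(Q3)** Let $\Phi_j$ be $M$-quasiconformal on one domain, and let their values at two points converge to distinct finite limits. Then a subsequence converges, locally uniformly and weakly in $H^1_{\rm loc}$, to an $M$-quasiconformal map.

Put $B_\Phi=J_\Phi(D\Phi^TD\Phi)^{-1}$. In the coordinates given by $\Phi$, the integral $\int B_\Phi\nabla w\cdot\nabla\psi$ becomes the Euclidean Dirichlet form. If $R$ is the real-linear map $g\mapsto\mu\bar g$, then $D\Phi=\partial\Phi\,(I+R)$ and $B_\Phi=(I+R)^{-1}(I-R)$. Thus, for $g,j\in\mathbb R^2=\mathbb C$,
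$$
B_\Phi g=j\iff g-j=\mu\,\overline{(g+j)}. \tag{5}
$$

Suppose $\mu$ is periodic. By uniqueness in (Q1), $\Phi$ conjugates the nonzero lattice translations to affine maps without fixed points, that is, to translations. These form a lattice. Fix $x^0\in\Omega$. There is then a unique *normalized* solution $\Phi=\xi+i\eta$, meaning that
$$
\Phi(x^0)=0,\qquad \Phi(x+e_1)=\Phi(x)+1+ic,\qquad \Phi(x+e_2)=\Phi(x)+iL \tag{6}
$$
for some $c\in\mathbb R$ and $L>0$. The function $\xi-x_1$ is periodic, and $\int_{\mathbb T}J_\Phi=L$.

If $\mu(\bar x)=\overline{\mu(x)}$, uniqueness shows that $\Phi(\bar x)-\overline{\Phi(x)}$ is an imaginary constant. We call such a $\Phi$ *symmetric*. It has $c=0$.

Let $\mathcal F$ be the set of normalized quasiconformal maps, symmetric if $r=1$, such that
$$
|D\Phi|^2\le\kappa J_\Phi\quad\text{almost everywhere on }X.
$$
No common bound is imposed outside $X$.

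**Lemma 5.** *The following hold with constants independent of $\Phi\in\mathcal F$.*

*(i) $L\ge L_0>0$ and $|c|\le C$. If $r=2$, also $L\le L_1$.*

*(ii) For each compact $Q\subset X$, $|\xi-x_1|\le C_Q$ on $Q$.*

*(iii) Let $U$ be a disc whose closure projects into $X$, and let $\theta>0$. Then for all smooth $v$ on $\mathbb C$,*
$$
\int_U|v\circ\Phi|^2\le\theta\int_{\Phi(U)}|\nabla v|^2+C_{U,\theta}\int_{\Phi(U)}|v|^2 .
$$

*Proof.* Join $x^0$ to $x^0+e_1$ by a polygonal path in $\Omega$. Integrate $D\Phi$ along small translates of this path and average. For a fixed compact $Q\subset X$, this gives
$$
1+c^2\le C\int_Q|D\Phi|^2\le C'L .
$$
If $r=2$, a path from $x^0$ to $x^0+e_2$ likewise gives $L^2\le C'L$. If $r=1$, then $c=0$. This proves (i).

By (i), (6) and (Q3), applied on an exhaustion of the connected set $\Omega$, every sequence in $\mathcal F$ has a subsequence that converges on $\Omega$, locally uniformly and weakly in $H^1_{\rm loc}$. The limit is locally quasiconformal. With periodicity and symmetry, this gives (ii).

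For (iii) we may assume $\overline U\subset\Omega$, again by periodicity and symmetry. If (iii) fails, there are $\Phi_j\in\mathcal F$ and $g_j=v_j\circ\Phi_j$ with
$$
\|g_j\|_U=1,\qquad\int_{\Phi_j(U)}|\nabla v_j|^2\le\theta^{-1},\qquad\int_{\Phi_j(U)}|v_j|^2\to0 .
$$
Since $\kappa$ is bounded on $U$, the $g_j$ are bounded in $H^1(U)$ and $\|g_jD\Phi_j\|_U\to0$. Pass to a subsequence with $g_j\to g$ and $D\Phi_j\rightharpoonup D\Phi$ in $L^2(U)$. Then $g\,D\Phi=0$, so $g=0$ by (Q2). This contradicts $\|g\|_U=1$. ∎

## 5. A Thomas estimate uniform in the conformal structure

**Lemma 6.** *For each compact $Q\subset X$ there is a positive nonincreasing function $\omega_Q$ on $[1,\infty)$, tending to zero, such that the following holds. Let $\Phi\in\mathcal F$ and $t\ge1$ satisfy*
$$
tL\in\pi+2\pi\mathbb Z. \tag{7}
$$
*Let $w\in H^1_{\rm loc}$ be a continuous $t$-function with*
$$
-\operatorname{div}(B_\Phi\nabla w)=e^{t\xi}(G_1+G_2),
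$$
*where $G_i\in L^2(\mathbb T)$ vanishes outside a compact set $Q_i\subset X$. Then*
$$
\|e^{-t\xi}w\|_Q\le\omega_Q(t)\sum_{i=1}^2\omega_{Q_i}(t)\|G_i\|_{Q_i}.
$$

*Proof.* Write $e^{-t\xi}w=v\circ\Phi$. Then $v$ is a continuous $H^1$ function on the flat torus $\mathbb T_\Phi=\mathbb C/\langle1+ic,\,iL\rangle$, whose coordinates we also call $(\xi,\eta)$. Put $G=G_1+G_2$. For Lipschitz $\chi$ on $\mathbb T_\Phi$, testing with $e^{-t\xi}\,\bar\chi\circ\Phi$ gives
$$
\int_{\mathbb T_\Phi}(\nabla v+tve_1)\cdot(\nabla\bar\chi-t\bar\chi e_1)=\int_{\mathbb T}G\;\bar\chi\circ\Phi . \tag{8}
$$
In the orthonormal Fourier basis, the left side is $\sum_{k\in\Lambda}p(k)\hat v(k)\overline{\hat\chi(k)}$, where
$$
\Lambda=\{k:\ Lk_2\in2\pi\mathbb Z,\ k_1+ck_2\in2\pi\mathbb Z\},\qquad p(k)=(k_1-it)^2+k_2^2 .
$$
We have $|p(k)|=|k-te_2|\,|k+te_2|$. Let $d(k)$ be the smaller factor. The larger factor is at least $t$, so
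$$
|p(k)|\ge\max\{d(k)^2,\ t\,d(k)\}.
$$
Let $\Lambda'=\Lambda$ if $r=2$, and $\Lambda'=\{k\in\Lambda:k_1\ne0\}$ if $r=1$. Then $d\ge d_0$ on $\Lambda'$. For $r=2$ we take $d_0=\pi/L_1$, by (7). For $r=1$ we take $d_0=2\pi$, since $c=0$.

Let $\chi$ be a trigonometric polynomial with frequencies in $\Lambda'$, and put $[\chi]^2=\sum|p||\hat\chi|^2$. Split $\chi=\chi_++\chi_-$ according to whether $k_2\ge0$ or $k_2<0$. Then
$$
\int_{\mathbb T_\Phi}|\nabla(e^{\mp it\eta}\chi_\pm)|^2=\sum d^2|\hat\chi_\pm|^2\le[\chi]^2,\qquad
\int_{\mathbb T_\Phi}|\chi_\pm|^2\le\frac{[\chi]^2}{td_0}.
$$
Cover $Q$ by finitely many discs as in Lemma 5(iii), of radius less than $\frac12$. Their images under $\Phi$ inject into $\mathbb T_\Phi$. Applying that lemma to $e^{\mp it\eta}\chi_\pm$ gives
$$
\|\chi\circ\Phi\|_Q\le\omega_Q(t)[\chi],\qquad
\omega_Q(t)^2=\inf_{\theta>0}\big(\theta+C_{Q,\theta}/t\big). \tag{9}
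$$
This $\omega_Q$ is nonincreasing and tends to zero.

For finite $S\subset\Lambda'$, let $v_S$ be the corresponding partial Fourier sum of $v$. In (8), take $\hat\chi=1_S\,\hat v\,p/|p|$. By (9), $[v_S]\le\sum_i\omega_{Q_i}(t)\|G_i\|_{Q_i}$. A second use of (9) gives the asserted bound for $v_S\circ\Phi$. By Fatou's lemma and (Q2), it holds for the whole part of $v$ with frequencies in $\Lambda'$. This completes the case $r=2$.

If $r=1$, the remaining part of $v$ is $v_0(\eta)=\int_0^1v\,d\xi$. Fix $\eta_0$ and let $\chi$ be the $L$-periodic function with
$$
\chi(\eta)=-\frac{\sin t(\eta-\eta_0)}{2t}\qquad(\eta_0\le\eta\le\eta_0+L).
$$
By (7), $\chi$ is Lipschitz and $-\chi''-t^2\chi$ is the unit point mass at $\eta_0$. The left side of (8) is therefore $v_0(\eta_0)$. Hence
$$
\sup|v_0|\le\frac1{2t}\sum_i\|G_i\|_{Q_i},
$$
however large $L$ is. Adding $t^{-1/2}$ to every $\omega_Q(t)$ completes the proof. ∎

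## 6. Proof of Theorem 1

**Lemma 7.** *Let $\sigma_t,w_t$ be as in Proposition 4, and let $t_0\ge1$. There are $t\ge t_0$ and $\Phi\in\mathcal F$ satisfying (7) and*
$$
B_\Phi\nabla w_t=\sigma_t\nabla w_t\quad\text{almost everywhere.}
$$

*Proof.* Regard the real periodic vector fields $g_t=e^{-tx_1}\nabla w_t$ and $j_t=\sigma_tg_t$ as complex-valued functions. For $s>0$ put
$$
\mu_{t,s}=\frac{(g_t-j_t)(g_t+j_t)}{|g_t+j_t|^2+s}.
$$
At a point where $M^{-1}\le\sigma_t\le M$, the matrix $(I-\sigma_t)(I+\sigma_t)^{-1}$ has norm at most $\frac{M-1}{M+1}$. Hence $|\mu_{t,s}|\le\frac{M-1}{M+1}$ there. If $r=1$, then $\mu_{t,s}(\bar x)=\overline{\mu_{t,s}(x)}$.

So the normalized solution $\Phi_{t,s}$ belongs to $\mathcal F$. For $t$ in a bounded interval, it is also $M$-quasiconformal on all of $\mathbb C$, with $M$ depending only on the interval. Let $L(t,s)$ be its parameter $L$ in (6).

For fixed $s$, the coefficient $\mu_{t,s}$ is continuous in measure as a function of $t$. As $t'\to t$, every limit of $\Phi_{t',s}$ supplied by (Q3) is therefore a normalized solution for $\mu_{t,s}$. By uniqueness it equals $\Phi_{t,s}$. Thus $L(t,s)$ is continuous in $t$.

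A normalized $M$-quasiconformal map satisfies
$$
L=\Big|\int_{\mathbb T}\partial_{x_2}\Phi\Big|\le(ML)^{1/2},
$$
so $L\le M$. Hence $L(t_0,s)\le M_0$ with $M_0$ independent of $s$. Choose $t_1>t_0$ with $t_1L_0\ge t_0M_0+2\pi$. By Lemma 5(i) and the intermediate value theorem, for each $s$ there is $t(s)\in[t_0,t_1]$ with
$$
t(s)\,L(t(s),s)\in\pi+2\pi\mathbb Z .
$$

Let $s\to0$ along a sequence such that $t(s)\to t$, such that $g_{t(s)}\to g_t$ and $j_{t(s)}\to j_t$ almost everywhere, and such that $\Phi_{t(s),s}\to\Phi$ as in (Q3). The limit is normalized, is symmetric if $r=1$, and satisfies (7). Applying (Q3) on small discs and using the continuity of $\kappa$, we get $\Phi\in\mathcal F$.

On the set $\{g_t\ne0\}$, the coefficients $\mu_{t(s),s}$ converge boundedly almost everywhere to $(g_t-j_t)/\overline{(g_t+j_t)}$. By weak convergence of the derivatives, this is the Beltrami coefficient of $\Phi$ on that set. So (5) gives $B_\Phi g_t=j_t$ there. Where $g_t=0$, the identity is trivial. ∎

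We now finish the proof. The class $\mathcal F$, the constants $C_Q$ and the functions $\omega_Q$ do not depend on the sequence $\delta_n$. We may therefore apply Proposition 4 with
$$
\delta_n^{-1}=2\,\omega_{K_{n+1}}(1)^2\exp\big(2(n+1)C_{K_{n+1}}\big).
$$
Choose $t_0\ge1$ with $C_0\,\omega_{K_0}(t_0)^2\le\frac12$, and take $t$ and $\Phi$ from Lemma 7. Let $n=\lfloor t\rfloor$, $Q=K_{n+1}$, $z=e^{-t\xi}w_t$ and $G=e^{-t\xi}E_t$. By Proposition 4(b),
$$
-\operatorname{div}(B_\Phi\nabla w_t)=e^{t\xi}(q_tz+G).
$$
Put $Y=C_0\,\omega_{K_0}(t)\|z\|_{K_0}+\omega_Q(t)\|G\|_Q$. Lemma 6 gives
$$
\|z\|_{K_0}\le\omega_{K_0}(t)Y,\qquad \|z\|_Q\le\omega_Q(t)Y .
$$
The first inequality implies $Y\le\frac12Y+\omega_Q(t)\|G\|_Q$. The second then gives $\|z\|_Q\le2\omega_Q(1)^2\|G\|_Q$. By Lemma 5(ii),
$$
\|e^{-tx_1}w_t\|_Q\le\delta_n^{-1}\|e^{-tx_1}E_t\|_Q .
$$
This contradicts Proposition 4(c). Hence $H$ has no eigenvalues, and Theorem 1 is proved. ∎

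## 7. Proof of Theorem 2

The notation of this section is independent of the preceding ones. As in the examples of Pliś, Miller [18] and Filonov [7], we pass through ever higher Fourier modes within a finite distance. Alternating the direction of rotation is an idea of Meshkov [17]. The new point is to keep the coefficients Hermitian.

Outside the unit disc, use logarithmic polar coordinates, writing a point as $e^{x+iy}$. The equation becomes
$$
\operatorname{div}j+e^{2x}u=0,\qquad j=\tilde A\nabla u, \tag{10}
$$
where $\tilde A$ is $A$ conjugated by a rotation. Let $N$ be a large integer and $\ell=N^2$. All implied constants below are absolute.

We shall construct $u,j$ satisfying the first equation in (10), with $\nabla u\ne0$ and
$$
\overline{\nabla u}\cdot j\in\mathbb R,\qquad |j-\nabla u|=O(1/N)\,|\nabla u|. \tag{11}
$$
Given these, put $p=\nabla u$, $e=j-p$ and
$$
\tilde A=I+\frac{ep^*+pe^*}{|p|^2}-\frac{(p^*e)\,pp^*}{|p|^4}.
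$$
Since $p^*e$ is real, $\tilde A$ is Hermitian, $\tilde Ap=j$, and $\tilde A=I+O(1/N)$.

**One block.** Let $m,n$ be integers with $m\ge10\ell^2$ and $\nu=n/m\in[1,1+1/\ell]$. On an interval $[x_0,x_0+2\ell/m]\subset[0,1]$, take real Lipschitz functions $a,b,c,d$ of $x$ and set
$$
\begin{aligned}
u&=a\,e^{imy}+c\,e^{-iny},\\
j_1&=-mb\,e^{imy}-nd\,e^{-iny},\\
j_2&=-i\big(b'-e^{2x}a/m\big)e^{imy}+i\big(d'-e^{2x}c/n\big)e^{-iny}.
\end{aligned}
$$
Then $\operatorname{div}j+e^{2x}u=0$. Comparing the coefficients of $e^{\pm i(m+n)y}$ shows that $\overline{\nabla u}\cdot j$ is real exactly when
$$
m(bc'+ad')-n(cb'+da')=e^{2x}(\nu^{-1}-\nu)\,ac .
$$
Put $s=m(x-x_0)/\ell\in[0,2]$ and write
$$
(a,b)=e^{-m(x-x_0)}(\alpha,\beta)(s),\qquad (c,d)=e^{-n(x-x_0)}(\gamma,\delta)(s).
$$
With dots denoting $s$-derivatives, the reality condition becomes
$$
\beta\dot\gamma+\alpha\dot\delta-\nu(\gamma\dot\beta+\delta\dot\alpha)=\tau(s)\,\alpha\gamma, \tag{12}
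$$
where $\tau=\ell m^{-2}(\nu^{-1}-\nu)e^{2x}$ satisfies $|\tau|\le1/N$.

We first solve (12) on $[0,1]$, taking $(\alpha,\beta,\gamma,\delta)$ from $(1,1,0,0)$ to $(1,1,1,1)$. This step uses only $\frac12\le\nu\le2$ and $|\tau|\le1/N$. For $\vartheta\in[0,2]$ let
$$
\beta=1,\qquad \alpha=1+\frac{\vartheta}{\pi N}\big(1-\cos2\pi N^2s\big),\qquad \delta=s+\frac{\sin2\pi N^2s}{N},
$$
and let $\gamma$ solve the linear equation (12) with $\gamma(0)=0$. Direct integration gives $\int_0^s\alpha\dot\delta=(1-\vartheta)s+O(1/N)$. By Gronwall's inequality,
$$
\gamma=\nu\alpha\delta-(1+\nu)\int_0^s\alpha\dot\delta+\int_0^s\tau\alpha\gamma=\big((1+\nu)\vartheta-1\big)s+O(1/N).
$$
By the intermediate value theorem, some $\vartheta\in[0,2]$ gives $\gamma(1)=1$. For this choice, $\gamma=s+O(1/N)$.

Equation (12) keeps its form under the exchange $(\alpha,\beta)\leftrightarrow(\gamma,\delta)$, $s\mapsto2-s$, with $\nu$ replaced by $1/\nu$ and $\tau$ by $\tau(2-s)/\nu$. So the same construction continues the path on $[1,2]$, ending at $(0,0,1,1)$. On all of $[0,2]$ the four functions are $O(1)$, their derivatives are $O(N)$, and
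$$
|\alpha-\beta|+|\gamma-\delta|=O(1/N),\qquad\max(\alpha,\gamma)\ge1 .
$$

The vectors $P=\nabla e^{-m(x-x_0)+imy}$ and $Q=\nabla e^{-n(x-x_0)-iny}$ are orthogonal in $\mathbb C^2$, and $e^{-2}\le|Q|/|P|\le2$. Since $N/\ell=1/N$,
$$
\nabla u=\alpha P+\gamma Q+O(|P|/N),\qquad j=\beta P+\delta Q+O(|P|/N).
$$
This proves (11) and $\nabla u\ne0$. At the left end of the block, $u=e^{imy}$ and $j_1=-mu$. At the right end, $u=e^{-2\ell\nu}e^{-iny}$ and $j_1=-nu$.

**Gluing the blocks.** Let $m_0=10\ell^2$ and $m_{k+1}=m_k+\lfloor m_k/\ell\rfloor$. Then $(1+\frac1{2\ell})m_k\le m_{k+1}\le2m_k$, so
$$
x_\infty:=\sum_k\frac{2\ell}{m_k}\le\frac{2\ell(2\ell+1)}{m_0}<1.
$$
Starting at $x=0$, place the blocks with $(m,n)=(m_k,m_{k+1})$ one after another. Replace every second block by its complex conjugate, and multiply each block by a positive constant so that $u$ is continuous. Then the normal flux $j_1$ is continuous as well.

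On the $k$th block, $|u|+|\nabla u|+|j|=O(m_ke^{-2\ell k})$, which tends to zero. Setting $u=0$, $j=0$ and $\tilde A=I$ for $x\ge x_\infty$ therefore gives a Lipschitz weak solution of (10) on $x>0$.

**The unit disc.** Let $J$ be the Bessel function of order $m_0$. Between $0$ and the first positive zero of $J$, the function $J'(z)/(zJ(z))$ runs from $+\infty$ to $-\infty$. Choose $z$ where it equals $-m_0$. In polar coordinates $(\varrho,y)$ on the unit disc, set
$$
A=z^{-2}I,\qquad u=\frac{J(z\varrho)}{J(z)}\,e^{im_0y}.
$$
Then $-\operatorname{div}(A\nabla u)=u$ in the disc. On the unit circle, $u=e^{im_0y}$ and the outward flux is $-m_0u$, which matches the first block.

The resulting $A$ is real in the unit disc and equals $I+O(1/N)$ outside it. Taking $N$ large proves Theorem 2. ∎
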